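\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathrm E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
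\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\title{Stability with unitary coefficients and higher property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We set up a homological stability argument that allows arbitrary unitary representations as coefficients, in ordinary and in bounded cohomology. Let $R$ be a ring of finite Bass stable rank. We deduce that the bounded cohomology of the elementary group $\E_n(R)$, with coefficients in any unitary representation without invariant vectors, vanishes in a range of slope $1/2$. If $R$ is also finitely generated, then the ordinary cohomology vanishes in a range of slope $1/6$. In particular, the universal lattices $\SL_n(\Z[x_1,\dots,x_k])$ have higher property (T) in a linear range. In that range we compute the cohomology of all their finite index subgroups with all unitary coefficients. The proofs combine complexes of unimodular sequences with estimates for angles between spaces of invariant vectors and a higher degree form of relative property (T).
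\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unitary representation $V$ of a discrete group $\Gamma$ can serve as coefficients for group cohomology $H^*$ and for bounded cohomology $H^*_b$. Write $\HH^*$ for either theory. The invariant vectors contribute a direct summand
\begin{equation}\label{eq:invariants}
\HH^q(\Gamma;V^\Gamma)\hookrightarrow \HH^q(\Gamma;V),
\end{equation}
and many rigidity properties of $\Gamma$ assert that this summand is everything. For ordinary cohomology in degree one, this is the cohomological form of Kazhdan's property (T). Following Bader--Sauer \cite{BS}, we say that $\Gamma$ has \emph{property $(T_q)$} if \eqref{eq:invariants} is an isomorphism in ordinary cohomology, for all $V$ and in all degrees up to $q$.

Results of this kind in high degrees have two main sources. One is Garland's method for groups acting on buildings and similar complexes \cite{Gar,DJ}. The other is the theory of lattices in semisimple groups, where they were obtained by Monod for bounded cohomology \cite{Mon07,Mon10} and by Bader--Sauer for ordinary cohomology \cite{BS}; see \cite{BBBS,BGGS} for recent developments. Both rely on an ambient locally compact group. No suitable ambient group is known for linear groups over general rings, such as Shalom's \emph{universal lattices} $\SL_n(\Z[x_1,\dots,x_k])$. Already property (T) for these groups required new methods \cite{Sha,EJ}.

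For trivial coefficients, Kastenholz--Sroka \cite{KS} showed how to do without the ambient group. They extended bounded cohomological stability from arithmetic rings to all rings of finite stable rank, by proving that van der Kallen's complexes of unimodular sequences \cite{vdK} are uniformly acyclic. The purpose of this article is to do the same for the vanishing theorems, in both cohomology theories.

\subsection{Bounded cohomology of linear groups}

Let $\E_n(R)\leq \GL_n(R)$ be the subgroup generated by the elementary matrices over a unital ring $R$, and let $\sr(R)$ be the Bass stable rank. For instance, $\sr(R)=1$ if $R$ is semilocal, and $\sr(R)\leq d+1$ if $R$ is commutative and Noetherian of Krull dimension $d$ \cite[Section 4.1]{HO}.

\begin{thmA}\label{thm:A}
Let $R$ be a ring of finite stable rank, let $n\geq 2q+\sr(R)+40$, and let $\E_n(R)\leq G\leq \GL_n(R)$. For every unitary representation $V$ of $G$, the map
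\[
H^q_b(G;V^{\E_n(R)})\longrightarrow H^q_b(G;V)
\]
is an isomorphism.
\end{thmA}

The slope is that of the stability theorem in \cite{KS}, and no finiteness condition is imposed on $R$ or $V$. For $S$-arithmetic groups such vanishing results are due to Monod \cite{Mon07,Mon10}. For universal lattices, the closest earlier result is Mimura's theorem that the comparison map in degree two is injective for coefficients without invariant vectors \cite{Mim}.

\subsection{Higher property (T)}

Our main result is the counterpart in ordinary cohomology. It applies in particular to every finitely generated commutative ring.

\begin{thmA}\label{thm:B}
Let $R$ be a finitely generated ring of finite stable rank, let $n\geq 6q+3\sr(R)+40$, and let $\E_n(R)\leq G\leq \GL_n(R)$. For every unitary representation $V$ of $G$, the map
\[
H^q(G;V^{\E_n(R)})\longrightarrow H^q(G;V)
\]
is an isomorphism. In particular, $\E_n(R)$ has property $(T_q)$.
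\end{thmA}

Degree one is covered by the theorems of Shalom--Vaserstein (see \cite{Sha}) and Ershov--Jaikin-Zapirain \cite{EJ}. For $R=\Z$, Bader--Sauer \cite{BS} proved property $(T_{n-2})$, using the unitary dual of $\SL_n(\mathbb R)$ and higher filling functions. To our knowledge, property $(T_2)$ was not known for $\SL_n(\Z[x])$ for any $n$.

The proof passes through a higher degree version of relative property (T).

\begin{thmA}\label{thm:C}
Let $R$ be a finitely generated ring of finite stable rank and let $m\geq 6q+3\sr(R)+3$. Let $V$ be a unitary representation of $R^m\rtimes \E_m(R)$ in which $R^m$ has no nonzero invariant vector. Then
\[
H^j(R^m\rtimes \E_m(R);V)=0\quad\text{for all } j\leq q.
\]
\end{thmA}

\subsection{Finite index subgroups and algebraic K-theory}

Borel \cite{Bor} showed that, in a stable range, all finite index subgroups of $\SL_n(\Z)$ have the same real cohomology. Charney \cite{Cha} proved stability theorems for congruence subgroups over more general rings. The next corollary covers all finite index subgroups and all unitary coefficients. Let $\mathcal S_*(R)$ be the free graded-commutative $\Q$-algebra on the graded vector space $\bigoplus_{i\geq 2}K_i(R)\otimes\Q$.

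\begin{corA}\label{cor:D}
Let $\Gamma\leq \E_n(R)$ have finite index and let $V$ be a unitary representation of $\Gamma$.
\begin{enumerate}
\item If $R$, $n$ and $q$ are as in Theorem~\ref{thm:A}, then $H^q_b(\Gamma;V)\cong H^q_b(\E_n(R);V^\Gamma)$, where $\E_n(R)$ acts trivially on $V^\Gamma$.
\item If $R$, $n$ and $q$ are as in Theorem~\ref{thm:B}, then $H^q(\Gamma;V)\cong \Hom_\Q(\mathcal S_q(R),V^\Gamma)$.
\end{enumerate}
\end{corA}

For polynomial rings the answer is explicit. Recall that a group is \emph{Frobenius stable} if every sequence of maps to finite-dimensional unitary groups that is asymptotically multiplicative in the Frobenius norm is asymptotic to a sequence of homomorphisms \cite{DGLT}.

\begin{corA}\label{cor:E}
Let $R$ be $\Z[x_1,\dots,x_k]$ or $\F_p[x_1,\dots,x_k]$, and let $\Gamma\leq\SL_n(R)$ have finite index. If $q\geq1$ and $n\geq 6q+3k+46$, then every unitary representation $V$ of $\Gamma$ satisfies
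\[
H^q(\Gamma;V)\cong
\begin{cases}
\Lambda_\C[\beta_5,\beta_9,\beta_{13},\dots]^q\otimes V^\Gamma & \text{if } R=\Z[x_1,\dots,x_k],\\
0 & \text{if } R=\F_p[x_1,\dots,x_k].
\end{cases}
\]
Here $\beta_i$ is an exterior generator of degree $i$. If $n\geq 3k+58$, then $\Gamma$ is Frobenius stable.
\end{corA}

\subsection{The method and previous works}

Twisted homological stability usually assumes that the coefficients are polynomial \cite{vdK,RWW}; Miller--Patzt--Petersen--Randal-Williams \cite{MPPR} obtain ranges that are uniform over algebraic representations. A unitary representation has no such structure, and it typically acquires invariant vectors when restricted to a subgroup. For $V$ without invariant vectors, we prove that the restriction map
\[
\HH^q(\E_n(R);V)\to\HH^q(\E_{n-1}(R);V)
\]
is both injective and zero.

For injectivity we use Quillen's spectral sequence, which De la Cruz Mengual--Hartnick \cite{DH} adapted to bounded cohomology. By induction on the degree, its rows reduce to a complex of spaces of invariant vectors. The orthogonal projections onto these spaces commute up to an exponentially small error, and this forces the complex to be exact. The last step is a form of Garland's method, phrased with angles as in \cite{DJ}. The estimate on projections is a finite counterpart of the independence properties of unitary representations of oligomorphic groups \cite{Tsa}. Its inputs are the Kazhdan subsets of \cite{EJ} and a simple relative of the invariant measure arguments used for relative property (T), see \cite{Kas}.

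For vanishing, we factor the restriction through two opposite parabolic subgroups. A restricted class is then supported on the invariant vectors of each of the two unipotent radicals, and these two subspaces are at a positive angle. In bounded cohomology the first assertion holds by amenability, which Monod exploited in a similar way \cite{Mon07}. In ordinary cohomology it is Theorem~\ref{thm:C}. To prove that theorem, we resolve $V$ using only those simplices whose stabilizers contain many commuting Kazhdan subgroups without invariant vectors. Exactness of the resolution comes down to van der Kallen's acyclicity theorem for unimodular sequences in an affine hyperplane.

\subsection{Limitations and outlook}

We have not optimized the constants, and for arithmetic groups the ranges of \cite{Mon10,BS} are larger than ours. The range in Theorem~\ref{thm:B} cannot be better than linear, since $\SL_n(\F_p[t])$ has a nonzero $\ell^2$-Betti number in degree $n-1$ (see \cite{PST}). Finite generation cannot be dropped from it, since $\SL_n(\Q)$ does not have property (T). We do not treat the symplectic and orthogonal groups that are also studied in \cite{KS}.

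The framework of Section~\ref{sec:framework} is not specific to linear groups, but our way of showing that the restriction map is zero is. This leaves the following open.

\begin{question}
The group $\operatorname{Aut}(F_n)$ has property (T) for large $n$ \cite{KKN}. Does it have property $(T_q)$ when $n$ is large compared to $q$?
\end{question}

\subsection{Outline}

Section~\ref{sec:prelim} collects facts on cohomology with unitary coefficients, and Section~\ref{sec:framework} develops the stability framework. In Section~\ref{sec:main} we deduce Theorems~\ref{thm:A} and~\ref{thm:B} and their corollaries, assuming two angle estimates and Theorem~\ref{thm:C}. The estimates are established in Section~\ref{sec:angles}. Section~\ref{sec:blocks} contains an acyclicity result, which is used in Section~\ref{sec:relative} to prove Theorem~\ref{thm:C}.

\section{Cohomology with unitary coefficients}\label{sec:prelim}

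This section fixes notation and constructs the spectral sequence on which our induction rests. All groups are discrete, and Hilbert spaces are complex and need not be separable. We refer to the choices $\HH=H$ and $\HH=H_b$ as the \emph{ordinary case} and the \emph{bounded case}.

\subsection{Invariant vectors}

Let $V$ be a unitary representation of $G$. For a subgroup $L\leq G$, we write $P_L$ for the orthogonal projection onto $V^L$. Every element that normalizes $L$ commutes with $P_L$. Hence, if a subgroup $L'$ normalizes $L$, then
\begin{equation}\label{eq:commute}
P_LP_{L'}=P_{L'}P_L=P_{LL'}.
\end{equation}
A bounded equivariant operator $T$ induces a map $T_*$ on $\HH^*$, additively and functorially in $T$. If $W\subseteq V$ is a closed invariant subspace, then $\HH^*(G;W)$ is a direct summand of $\HH^*(G;V)$, and we regard it as a subspace.

We use Shapiro's lemma and the triviality of inner automorphisms in both theories. The latter has the following consequence. If $g\in G$ centralizes $L$ and $x$ is a class of $G$ with any coefficients, then
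\begin{equation}\label{eq:inner}
g_*(x|_L)=x|_L.
\end{equation}

We also need two facts about a normal subgroup $N$ of a group $H$ and a unitary representation $V$ of $H$; see \cite[Chapters 7 and 8]{Mon01}. If $N$ is amenable, then inflation $H^*_b(H/N;V^N)\to H^*_b(H;V)$ is an isomorphism. If $H/N$ is amenable, then restriction to $N$ is injective on $H^*_b(H;V)$. Both are proved by averaging against an invariant mean, which requires no countability assumption. The first fact implies the next lemma, since restriction to $L$ is left inverse to inflation.

\begin{lemma}\label{lem:amenable}
Let $H=N\rtimes L$ with $N$ amenable. Then the restriction $H^*_b(H;V)\to H^*_b(L;V)$ is injective with image $H^*_b(L;V^N)$.
\end{lemma}

\subsection{Semi-simplicial sets}

It is convenient to index simplices by their number of vertices, which we call their \emph{length}. For a semi-simplicial set $Y$, the set $Y_p$ thus consists of the $(p-1)$-dimensional simplices, and $Y_0$ is a point. The face maps are $d_0,\dots,d_p\colon Y_{p+1}\to Y_p$. Let $C_\bullet=\mathbb R[Y_\bullet]$ be the reduced chain complex with its $\ell^1$-norm.

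\begin{definition}
We call $Y$ \emph{$d$-acyclic} if every cycle in $C_p$ with $p\leq d+1$ is a boundary. As in \cite{KS}, we call $Y$ \emph{uniformly $d$-acyclic} if, for some constant $K$, every such cycle $z$ bounds a chain of norm at most $K\|z\|$.
\end{definition}

Suppose that $G$ acts on $Y$. Let $\cC^p$ be the $G$-module of all maps $Y_p\to V$ in the ordinary case, and of all bounded maps in the bounded case.

\begin{lemma}\label{lem:ss}
Assume that $Y$ is $q$-acyclic, and uniformly so in the bounded case. Then there is a first quadrant spectral sequence with $\cE_1^{p,j}=\HH^j(G;\cC^p)$ and with $\cE_\infty^{p,j}=0$ for $p+j\leq q+1$. Its first differential is induced by the coboundary of $\cC^\bullet$.
\end{lemma}

\begin{proof}
Define linear maps $k\colon C_p\to C_{p+1}$ for $p\leq q+1$ inductively, by sending a simplex $\sigma$ to a filling of the cycle $\sigma-k\partial\sigma$. In the bounded case, choose the fillings with norms bounded independently of $\sigma$. Precomposition with $k$ contracts $\cC^\bullet$ in degrees $p\leq q+1$, by bounded operators in the bounded case.

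Consider the double complex of inhomogeneous $j$-cochains of $G$ with values in $\cC^p$, taken to be bounded in the bounded case. It is exact in the $p$-direction for $p\leq q+1$. Its total complex therefore has no cohomology in degrees at most $q+1$. Filtering by $p$ gives the spectral sequence.
\end{proof}

\section{A framework for stability with unitary coefficients}\label{sec:framework}

In this section we isolate conditions on a sequence of groups that imply stability for trivial coefficients and vanishing for all other unitary coefficients. The first three are the usual hypotheses of Quillen's argument, compare \cite{DH} and \cite[Section 3]{KS}. The fourth replaces the polynomiality of the coefficients. For a simplex $\sigma$ of a semi-simplicial $G$-set, let $P_\sigma$ be the projection onto the vectors fixed by its stabilizer.

\begin{definition}\label{def:admissible}
Let $G=L_0\geq L_1\geq\dots\geq L_{q+3}$ be groups. An action of $G$ on a semi-simplicial set $Y$ is \emph{admissible of level $q$} if there are simplices $\sigma_p\in Y_p$, for $p\leq q+3$, such that the following hold.
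\begin{enumerate}[(i)]
\item $Y$ is $q$-acyclic, and uniformly so in the bounded case.
\item For $p\leq q+3$, the action on $Y_p$ is transitive and the stabilizer of $\sigma_p$ has the form $H_p=N_p\rtimes L_p$. The group $N_p$ is trivial in the ordinary case and amenable in the bounded case.
\item For $0\leq i\leq p\leq q+2$, there is an element $g_{p,i}\in G$ that centralizes $L_{p+1}$ and satisfies $d_i\sigma_{p+1}=g_{p,i}\sigma_p$.
\item Let $1\leq p\leq q+1$. Let $\sigma$ and $\sigma'$ be obtained from a simplex of length $p+1$ by omitting one vertex each, in different positions, and let $\tau$ be obtained by omitting both. Then every unitary representation of $G$ satisfies
\[
\|P_\sigma P_{\sigma'}-P_\tau\|\leq \frac1{2p}.
\]
\end{enumerate}
\end{definition}

Fix such an action and a unitary representation $V$ of $G$. We set
\[
V_p=V^{H_p},\qquad \partial=\sum_{i=0}^p(-1)^ig_{p,i}\colon V_p\to V_{p+1}.
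\]
Evaluation at $\sigma_p$ identifies the space of equivariant maps $Y_p\to V$ with $V_p$. Under this identification $\partial$ is the simplicial coboundary.

\begin{lemma}\label{lem:garland}
For $1\leq p\leq q+1$ there are bounded operators $h'\colon V_p\to V_{p-1}$ and $h''\colon V_{p+1}\to V_p$ such that $\partial h'+h''\partial$ is the identity of $V_p$.
\end{lemma}

\begin{proof}
Let $0\leq p\leq q+1$. Given $\sigma\in Y_p$, choose $\rho\in Y_{p+1}$ with $d_0\rho=\sigma$. Define $h\colon V_{p+1}\to V_p$ on equivariant maps by
\[
(hf)(\sigma)=P_\sigma f(\rho).
\]
By (ii), the stabilizer of $\sigma$ is transitive on the choices of $\rho$, so $h$ is well defined. It has norm at most one.

Now let $f\in V_p$. Since $d_0d_{i+1}\rho=d_i\sigma$, we have
\begin{align*}
(h\partial f)(\sigma)&=f(\sigma)-\sum_{i=0}^{p-1}(-1)^iP_\sigma f(d_{i+1}\rho),\\
(\partial hf)(\sigma)&=\sum_{i=0}^{p-1}(-1)^iP_{d_i\sigma}f(d_{i+1}\rho).
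\end{align*}
The vector $f(d_{i+1}\rho)$ is fixed by $P_{d_{i+1}\rho}$ and has norm $\|f\|$. By (iv), the operator $D_p=\partial h+h\partial$ on $V_p$ therefore satisfies $\|D_p-1\|\leq1/2$, so it is invertible. For $p\geq1$ we have $D_p\partial=\partial D_{p-1}$. Hence we can take $h'=D_{p-1}^{-1}h$ and $h''=D_p^{-1}h$.
\end{proof}

Next we describe the first page of the spectral sequence of Lemma~\ref{lem:ss}.

\begin{lemma}\label{lem:page}
For $p\leq q+3$ we have $\cE_1^{p,j}=\HH^j(L_p;V^{N_p})\subseteq\HH^j(L_p;V)$. For $p\leq q+2$, the first differential sends $x\in\cE_1^{p,j}$ to
\[
\sum_{i=0}^p(-1)^i(g_{p,i})_*(x|_{L_{p+1}}).
\]
\end{lemma}

\begin{proof}
By Shapiro's lemma and Lemma~\ref{lem:amenable}, the map $\xi\mapsto(\ev_{\sigma_p})_*(\xi|_{L_p})$ is an isomorphism from $\HH^j(G;\cC^p)$ to $\HH^j(L_p;V^{N_p})$. The $i$-th coface followed by $\ev_{\sigma_{p+1}}$ is the map
\[
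\ev_{g_{p,i}\sigma_p}=g_{p,i}\circ\ev_{\sigma_p}\circ\, g_{p,i}^{-1}.
\]
All three factors are $L_{p+1}$-equivariant, and $g_{p,i}^{-1}$ fixes $\xi|_{L_{p+1}}$ by \eqref{eq:inner}. This gives the formula.
\end{proof}

We can now prove the general stability and vanishing theorem.

\begin{theorem}\label{thm:framework}
Let $\Gamma_0\leq\Gamma_1\leq\cdots$ be groups, and let $a\geq2$ and $b\geq3$ be integers. Assume the following whenever $q\geq1$ and $n\geq aq+b$.
\begin{enumerate}[(a)]
\item $\Gamma_n$ has an admissible action of level $q$ with $L_p=\Gamma_{n-p}$.
\item The restriction $\HH^q(\Gamma_n;V)\to\HH^q(\Gamma_{n-1};V)$ is zero for every unitary representation $V$ with $V^{\Gamma_n}=0$.
\end{enumerate}
Then the following hold for all $q\geq0$ and $n\geq aq+b$.
\begin{enumerate}
\item[(S)] The restriction $\HH^q(\Gamma_n;W)\to\HH^q(\Gamma_{n-1};W)$ is bijective for every Hilbert space $W$ with the trivial action.
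\item[(V)] $\HH^q(\Gamma_n;V)=0$ for every unitary representation $V$ with $V^{\Gamma_n}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $q$, the case $q=0$ being clear. Let $q\geq1$ and $n\geq aq+b$. If
\begin{equation}\label{eq:range}
j<q\quad\text{and}\quad p\leq 2(q-j),
\end{equation}
then $n-p\geq aj+b$. In that case (S) and (V) hold for $L_p$ in degree $j$, by the induction hypothesis. The differentials on the $r$-th page have bidegree $(r,1-r)$.

\textsl{Step 1: Proof of (S).} Take $W$ as coefficients. By Lemma~\ref{lem:page}, the first differential out of column $p$ is the restriction from $L_p$ to $L_{p+1}$ if $p$ is even, and zero if $p$ is odd. Let $j<q$ and $p+j\in\{q+1,q+2\}$. If $p$ is even, then $(p,j)$ satisfies \eqref{eq:range}, so the differential out of $\cE_1^{p,j}$ is injective. If $p$ is odd, then $(p-1,j)$ satisfies \eqref{eq:range}, so the differential into $\cE_1^{p,j}$ is surjective. In both cases $\cE_2^{p,j}=0$.

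It follows that $\cE_2^{0,q}$ and $\cE_2^{1,q}$ survive to the limit, and therefore vanish. These two groups are the kernel and the cokernel of the map in (S).

\textsl{Step 2: Proof of (V).} Take $V$ as coefficients. We claim that $\cE_2^{p,j}=0$ if $j<q$ and $p+j=q+1$. Both $(p,j)$ and $(p-1,j)$ satisfy \eqref{eq:range}. Applying (V) to the orthogonal complement of $V_p$ in $V^{N_p}$ gives
\[
\cE_1^{p,j}=\HH^j(L_p;V_p).
\]
From now on we regard $V_{p-1}$, $V_p$ and $V_{p+1}$ as Hilbert spaces with trivial actions, so that the operators $\partial$, $h'$ and $h''$ of Lemma~\ref{lem:garland} are equivariant.

Let $x\in\cE_1^{p,j}$ be a cocycle for the first differential. By Lemma~\ref{lem:page}, the class $\partial_*x\in\HH^j(L_p;V_{p+1})$ restricts to zero in the summand $\HH^j(L_{p+1};V_{p+1})$ of $\HH^j(L_{p+1};V)$. By (S) we get $\partial_*x=0$, and hence $x=\partial_*h'_*x$. Using (S) again, we extend $h'_*x\in\HH^j(L_p;V_{p-1})$ to a class
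\[
y\in\HH^j(L_{p-1};V_{p-1})\subseteq\cE_1^{p-1,j}.
\]
The first differential sends $y$ to $x$, which proves the claim.

Consequently $\cE_2^{0,q}$ survives to the limit and vanishes. This says that the restriction $\HH^q(\Gamma_n;V)\to\HH^q(\Gamma_{n-1};V)$ is injective. It is also zero by (b), so (V) follows.
\end{proof}

\section{Vanishing theorems for elementary groups}\label{sec:main}

In this section we verify the hypotheses of Theorem~\ref{thm:framework} for the groups $\E_n(R)$. The two angle estimates and Theorem~\ref{thm:C} are taken for granted here and proved in the remaining sections.

\begin{convention}
$R$ is a nonzero unital ring of finite stable rank $s=\sr(R)$. Thus $s\geq1$ is minimal such that every unimodular vector with more than $s$ entries can be shortened to a unimodular vector, by adding multiples of its last entry to the others. We view $R^n$ as a right module of columns with basis $e_1,\dots,e_n$. Elementary matrices are denoted by $e_{ij}(r)$, and we abbreviate $\E_n=\E_n(R)$. For $J\subseteq\{1,\dots,n\}$, the subgroup generated by the $e_{ij}(r)$ with $i,j\in J$ is denoted by $\E_J$.
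\end{convention}

\subsection{Stable rank and complexes of frames}

We use the following results of Bass and Vaserstein; see \cite[Chapter 4]{HO} and \cite{Vas}.
\begin{itemize}
\item For $m\geq s+1$, the group $\E_m$ is transitive on the unimodular vectors in $R^m$.
\item For $m\geq s+2$, the group $\E_m$ is normal in $\GL_m(R)$, and $\GL_m(R)/\E_m\to K_1(R)$ is an isomorphism. In particular, $\GL_m(R)\cap\E_n=\E_m$ for all $n\geq m$.
\item We have $\sr(R^{\mathrm{op}})=s$ and $\sr(\Mat_{3\times3}(R))\leq s$.
\end{itemize}

\begin{definition}
A \emph{$p$-frame} in $R^n$ is an $n\times p$ matrix $u$ that has a left inverse. A \emph{split $p$-frame} is a pair $(u,f)$ consisting of a $p$-frame $u$ and a left inverse $f$. Omitting a column of $u$, together with the corresponding row of $f$, defines semi-simplicial sets $X^n$ of frames and $W^n$ of split frames.
\end{definition}

\begin{theorem}\label{thm:acyclic}
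\leavevmode
\begin{enumerate}
\item \textup{(Kastenholz--Sroka \cite[Section 9]{KS})} $X^n$ is uniformly $(n-s-1)$-acyclic.
\item \textup{(Charney \cite{Cha}; Randal-Williams--Wahl \cite[Lemma 5.10]{RWW})} $W^n$ is $\lfloor(n-s-2)/2\rfloor$-acyclic.
\end{enumerate}
\end{theorem}

For $I\subseteq\{1,\dots,n\}$ with complement $I^c$, let $N_I\cong\Mat_{I\times I^c}(R)$ be the abelian group generated by the $e_{ij}(r)$ with $i\in I$ and $j\notin I$. Let $u_I$ be the frame with columns $e_i$ for $i\in I$, in any fixed order. Its transpose makes it into a split frame.

\begin{lemma}\label{lem:transitive}
If $p\leq n-s$, then $\E_n$ is transitive on $p$-frames and on split $p$-frames. If $|I|\leq n-s-2$, then the stabilizer of $u_I$ is $N_I\rtimes\E_{I^c}$ in $X^n$, and it is $\E_{I^c}$ in $W^n$.
\end{lemma}

\begin{proof}
A vector extends $u_I$ to a frame exactly when its projection to $R^{I^c}$ is unimodular. If $|I^c|\geq s+1$, then $\E_{I^c}$ moves this projection to a basis vector, and $N_I$ then clears the coordinates in $I$. Induction on $p$ gives transitivity on frames. The group $N_I$ is simply transitive on the left inverses of $u_I$, which gives transitivity on split frames. The stabilizers in $\GL_n(R)$ are $N_I\rtimes\GL(R^{I^c})$ and $\GL(R^{I^c})$, and we intersect them with $\E_n$.
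\end{proof}

\subsection{Admissible actions for elementary groups}

The following two propositions are proved in Section~\ref{sec:angles}. For $n\geq3$, let $U^+$ and $U^-$ be the subgroups of $\E_n$ generated by the matrices $e_{in}(r)$ and by the matrices $e_{ni}(r)$, respectively, where $i<n$. Both are abelian and normalized by $\E_{n-1}$.

\begin{proposition}\label{prop:gap}
Let $n\geq3$, and let $V$ be a unitary representation of $\E_n$ with $V^{\E_n}=0$. Then the operator
\[
T=(1-P_{U^+})+(1-P_{U^-})
\]
satisfies $T\geq2^{-12}$. In particular, it is invertible.
\end{proposition}

\begin{proposition}\label{prop:angle}
Let $H_I$ denote $\E_{I^c}$ for all $I$, or $N_I\rtimes\E_{I^c}$ for all $I$. Suppose that $m=|I^c|\geq3$, and let $a,b\in I^c$ be distinct. Then every unitary representation of $\E_n$ satisfies
\[
\|P_{H_{I\cup\{b\}}}P_{H_{I\cup\{a\}}}-P_{H_I}\|\leq2^{15-m/2}.
\]
\end{proposition}

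\begin{lemma}\label{lem:admissible}
Let $n\geq2q+s+40$ and $L_p=\E_{n-p}$. The action of $\E_n$ on $X^n$ is admissible of level $q$ in the bounded case. Its action on $W^n$ is admissible of level $q$ in the ordinary case.
\end{lemma}

\begin{proof}
Let $\sigma_p=(e_n,e_{n-1},\dots,e_{n-p+1})$, split by its transpose in the case of $W^n$. Conditions (i) and (ii) follow from Theorem~\ref{thm:acyclic} and Lemma~\ref{lem:transitive}.

For (iii), let $g_{p,i}$ be the signed permutation matrix in the last $p+1$ coordinates that sends $\sigma_p$ to $d_i\sigma_{p+1}$ and sends $e_{n-p}$ to plus or minus the omitted vector. We choose the sign so that the integral determinant is one. Then $g_{p,i}$ lies in $\E_n$ and centralizes $\E_{n-p-1}$.

For (iv), we may assume by transitivity that the given simplex is $\sigma_{p+1}$. Proposition~\ref{prop:angle} applies with $m=n-p+1$. Since $p\leq q+1$, we have $m\geq p+40$, and so $2^{15-m/2}\leq2^{-5-p/2}\leq1/(2p)$.
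\end{proof}

\subsection{Proofs of Theorem~\ref{thm:A} and Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
We apply Theorem~\ref{thm:framework} to $\Gamma_n=\E_n$. We take $(a,b)=(2,s+40)$ in the bounded case and $(a,b)=(6,3s+40)$ in the ordinary case. Hypothesis (a) is Lemma~\ref{lem:admissible}.

To check (b), let $V^{\E_n}=0$ and $x\in\HH^q(\E_n;V)$. The subspace $(1-P_{U^\pm})V$ is a representation of $U^\pm\rtimes\E_{n-1}$ without $U^\pm$-invariant vectors. We claim that
\[
\HH^q\bigl(U^\pm\rtimes\E_{n-1};(1-P_{U^\pm})V\bigr)=0.
\]
In the bounded case this holds because $U^\pm$ is abelian, hence amenable. In the ordinary case it is Theorem~\ref{thm:C} with $m=n-1$. For $U^+$ that theorem is applied to $R$. For $U^-$ it is applied to $R^{\mathrm{op}}$, by means of the inverse transpose.

Restricting $x$ to $\E_{n-1}$ through these two subgroups, we obtain $(1-P_{U^\pm})_*(x|_{\E_{n-1}})=0$ for both signs. Hence $T_*(x|_{\E_{n-1}})=0$. The operator $T$ commutes with $\E_{n-1}$ and is invertible by Proposition~\ref{prop:gap}. So $x|_{\E_{n-1}}=0$, which proves (b).

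Finally, let $\E_n\leq G\leq\GL_n(R)$ and let $V$ be a unitary representation of $G$. The orthogonal complement $V'$ of $V^{\E_n}$ is $G$-invariant, and (V) gives $\HH^j(\E_n;V')=0$ for all $j\leq q$. It follows that $\HH^q(G;V')=0$. In the ordinary case we use the Hochschild--Serre spectral sequence. In the bounded case we use that $G/\E_n$ is abelian, so that restriction to $\E_n$ is injective.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The representation of $\E_n$ induced from $V$ is unitary, and its space of invariant vectors is isomorphic to $V^\Gamma$. Shapiro's lemma and Theorem~\ref{thm:A} or~\ref{thm:B} give $\HH^q(\Gamma;V)\cong\HH^q(\E_n;V^\Gamma)$. This proves (1).

In the ordinary case the right hand side is $\Hom_\Q(H_q(\E_n;\Q),V^\Gamma)$. By (S), the group $H_q(\E_n;\Q)$ agrees with the rational homology of the stable elementary group $\E(R)$. The space $B\E(R)^+$ is a simply connected H-space with homotopy groups $K_i(R)$ for $i\geq2$. By the Milnor--Moore theorem, its rational homology is $\mathcal S_*(R)$.
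\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Here $s\leq k+2$, and $\E_n=\SL_n(R)$ by Suslin's theorem \cite{Sus}. By homotopy invariance, $K_*(R)$ is $K_*(\Z)$ or $K_*(\F_p)$. In degrees at least two, $K_*(\Z)\otimes\Q$ is one-dimensional in degrees $5,9,13,\dots$ and zero otherwise, and $K_*(\F_p)\otimes\Q$ is zero; see \cite{Bor} and \cite[Chapters IV and V]{Wei}. The formula now follows from Corollary~\ref{cor:D}.

If $n\geq3k+58$, we get $H^2(\Gamma;V)=0$ for all unitary $V$. The Steinberg group $\mathrm{St}_n(R)$ is finitely presented \cite{KM}. By stability for $K_2$ \cite{vdK2}, the kernel of $\mathrm{St}_n(R)\to\SL_n(R)$ is $K_2(R)$, which is finite. So $\Gamma$ is finitely presented. By \cite{DGLT}, a finitely presented group whose second cohomology vanishes for all unitary coefficients is Frobenius stable.
\end{proof}

\section{Angles between spaces of invariant vectors}\label{sec:angles}

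In this section we prove Propositions~\ref{prop:gap} and~\ref{prop:angle}. The arguments apply to every unital ring, and the constants do not depend on it.

\subsection{Opposite unipotent radicals}

Partition $\{1,\dots,n\}$ into three nonempty sets $J_1,J_2,J_3$. For $k\neq l$, let $X_{kl}$ be generated by the $e_{ij}(r)$ with $i\in J_k$ and $j\in J_l$. These six abelian subgroups generate $\E_n$ and form an $A_2$-system in the sense of \cite{EJ}. The following is therefore a special case of \cite[Theorem 5.5]{EJ}.

\begin{theorem}[Ershov--Jaikin-Zapirain]\label{thm:EJ}
Let $V$ be a unitary representation of $\E_n$ with $V^{\E_n}=0$. Then every $v\in V$ satisfies
\[
\sup\Bigl\{\|gv-v\| : g\in\bigcup_{k\neq l}X_{kl}\Bigr\}\geq\tfrac18\|v\|.
\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $v\in V$, and let $d$ be the larger of its distances to $V^{U^+}$ and to $V^{U^-}$. Then $\langle Tv,v\rangle\geq d^2$, and every element of $U^+\cup U^-$ moves $v$ by at most $2d$.

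Take $J_1=\{1\}$, $J_2=\{2,\dots,n-1\}$ and $J_3=\{n\}$. The groups $X_{13}$ and $X_{23}$ lie in $U^+$, and the groups $X_{31}$ and $X_{32}$ lie in $U^-$. Every element of $X_{12}$ is the commutator of $e_{1n}(1)$ with an element of $X_{32}$. Every element of $X_{21}$ is the commutator of an element of $X_{23}$ with $e_{n1}(1)$. So all elements of the six groups move $v$ by at most $8d$. Theorem~\ref{thm:EJ} gives $d\geq2^{-6}\|v\|$.
\end{proof}

\subsection{Almost commuting projections}

The exponential decay in Proposition~\ref{prop:angle} comes from the next lemma.

\begin{lemma}\label{lem:spread}
Let $A$ be an abelian group, let $m\geq2$, and let $V$ be a unitary representation of $A^m\rtimes\SL_m(\Z)$. Let $B\leq A^m$ consist of the elements whose $b$-th coordinate is zero. If $v\in V$ is fixed by $\SL_m(\Z)$ and is orthogonal to $V^{A^m}$, then
\[
\|P_Bv\|\leq2^{-(m-1)/2}\|v\|.
\]
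\end{lemma}

\begin{proof}
For $t\subseteq\{1,\dots,m\}\setminus\{b\}$, let $B_t=\{x\in A^m: x_b=\sum_{i\in t}x_i\}$. This is a translate of $B$ under $\SL_m(\Z)$, so $\|P_{B_t}v\|=\|P_Bv\|$.

Suppose that $i\in t\setminus t'$ and $y\in A$. Then $ye_i+ye_b\in B_t$ and $ye_i\in B_{t'}$. Hence $B_t+B_{t'}$ contains $Ae_b$, and so it equals $A^m$. By \eqref{eq:commute}, the $2^{m-1}$ projections $P_{B_t}-P_{A^m}$ are therefore pairwise orthogonal. Since $P_{A^m}v=0$, we obtain $2^{m-1}\|P_Bv\|^2\leq\|v\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:angle}]
We regard $V$ as a representation of $H_I$. Discarding its invariant vectors, we may assume that $P_{H_I}=0$. Write $L_a=\E_{I^c\setminus\{a\}}$ and $L_b=\E_{I^c\setminus\{b\}}$.

\textsl{Case 1: $H_I=\E_{I^c}$.} Renumber so that $I^c=\{1,\dots,m\}$ and $a=m$. Let $U^\pm\cong R^{m-1}$ and $T$ be as in Proposition~\ref{prop:gap} for the group $\E_m$. The projections $P_{U^\pm}$ commute with $P_{L_a}$.

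The group $L_b$ contains the elements of $U^\pm$ whose $b$-th coordinate is zero. A vector in the image of $(1-P_{U^\pm})P_{L_a}$ is fixed by $L_a$ and is orthogonal to $V^{U^\pm}$. Lemma~\ref{lem:spread}, with $m-1$ in place of $m$, gives
\[
\|P_{L_b}(1-P_{U^\pm})P_{L_a}\|\leq2^{-(m-2)/2}.
\]
Since $T$ commutes with $P_{L_a}$ and $\|T^{-1}\|\leq2^{12}$, we conclude that
\[
\|P_{L_b}P_{L_a}\|=\|P_{L_b}TP_{L_a}T^{-1}\|\leq2\cdot2^{-(m-2)/2}\cdot2^{12}=2^{14-m/2}.
\]

\textsl{Case 2: $H_I=N_I\rtimes\E_{I^c}$.} Put $P_a=P_{H_{I\cup\{a\}}}$ and $P_b=P_{H_{I\cup\{b\}}}$. Then $P_bP_a=P_bP_{L_b}P_{L_a}P_a$. By Case 1, this operator is within $2^{14-m/2}$ of $P_bP_{\E_{I^c}}P_a$.

Identify $N_I$ with $A^m$, where $A=R^I$. The group $H_{I\cup\{b\}}$ contains the elements of $N_I$ whose $b$-th coordinate is zero. A vector fixed by $\E_{I^c}$ is orthogonal to $V^{N_I}$, because $P_{N_I}P_{\E_{I^c}}=P_{H_I}=0$. Lemma~\ref{lem:spread} thus gives $\|P_bP_{\E_{I^c}}\|\leq2^{-(m-1)/2}$. The sum of the two bounds is at most $2^{15-m/2}$.
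\end{proof}

\section{Acyclicity results for complexes of blocks}\label{sec:blocks}

The proof of Theorem~\ref{thm:C} needs a complex whose stabilizers contain many commuting copies of $\E_3$. The complex must also remain highly acyclic after all vertices inside a given proper submodule are deleted. In this section we derive such a statement from van der Kallen's work.

\subsection{Posets of unimodular sequences}

Let $S$ be a ring of finite stable rank, and let $\epsilon_1,\epsilon_2,\dots$ be the standard basis of $S^\infty$. Let $\cU$ be the poset of nonempty unimodular sequences in $S^\infty$, ordered by passing to subsequences. For $X\subseteq S^\infty$, let $\cO(X)$ be the poset of nonempty sequences of distinct elements of $X$. For $F\subseteq\cU$ and a possibly empty sequence $v$, let $F_v$ be the set of nonempty sequences $w$ with $(w,v)\in F$.

\begin{theorem}[{van der Kallen \cite[2.6 and 2.13]{vdK}; see also \cite[Section 9]{KS}}]\label{thm:vdK}
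\leavevmode
\begin{enumerate}
\item Let $X=S^l+\epsilon_{l+1}$, and let $v$ be a unimodular sequence of length $k\geq0$. Then $\cO(X)\cap\cU_v$ is $(l-\sr(S)-1-k)$-acyclic.
\item Let $F\subseteq\cU$ be closed under passing to nonempty subsequences, and let $X\subseteq S^\infty$. Suppose that $F\cap\cO(X)$ is $d$-acyclic, and that $F_w\cap\cO(X)$ is $(d-k)$-acyclic for every $w\in F\setminus\cO(X)$ of length $k$. Then $F$ is $d$-acyclic.
\end{enumerate}
\end{theorem}

\subsection{Blocks outside a submodule}

\begin{definition}
A \emph{block} in $R^m$ is an orbit $B=u\cdot\E_3$ of a $3$-frame $u$ under right multiplication. We write $\bar B\subseteq R^m$ for the span of the columns of $u$. A \emph{block sequence} of length $p$ is a tuple of $p$ blocks whose representatives together form a $3p$-frame. These notions do not depend on the representatives.

Let $\sigma$ be a possibly empty block sequence and let $K\subseteq R^m$ be a submodule. We define $Z(\sigma,K)$ to be the semi-simplicial set of all $\tau$ such that $(\sigma,\tau)$ is a block sequence and $\bar B\not\subseteq K$ for every block $B$ of $\tau$.
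\end{definition}

\begin{proposition}\label{prop:blocks}
Let $m\geq3$, let $K\neq R^m$, and let $\sigma$ have length $k$. Then $Z(\sigma,K)$ is $(\lfloor m/3\rfloor-s-2-k)$-acyclic.
\end{proposition}

\begin{proof}
Put $l=\lfloor m/3\rfloor$ and $d=l-s-2-k$. Define $\widetilde Z$ in the same way as $Z(\sigma,K)$, but with $3$-frames in place of blocks as vertices. Choosing a representative of each block gives a section of the map $\widetilde Z\to Z(\sigma,K)$. It therefore suffices to show that $\widetilde Z$ is $d$-acyclic.

We first find an affine hyperplane that avoids $K$. Choose a maximal proper submodule $K'\supseteq K$. After permuting the basis, we have $e_{3l}\notin K'$, so the class of $e_{3l}$ generates the simple module $R^m/K'$. Subtracting suitable multiples of $e_{3l}$ from the other basis vectors, we may assume that they all lie in $K'$. Then no vector whose $3l$-th coordinate equals one lies in $K$.

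Let $S=\Mat_{3\times3}(R)$. By appending rows of zeros, we regard $m\times3$ matrices over $R$ as vectors in $S^{l+1}$. A sequence of such matrices forms a frame over $R$ exactly when it is unimodular over $S$. So the poset of simplices of $\widetilde Z$ is a subposet $F\subseteq\cU$ that is closed under passing to nonempty subsequences. It has the same homology as $\widetilde Z$.

Let $X=S^{l-1}+\epsilon_l$, and let $v$ be a sequence of representatives for $\sigma$. Every element of $X$ is an $m\times3$ matrix whose third column has $3l$-th coordinate one. Its span is therefore not contained in $K$. It follows that
\[
F\cap\cO(X)=\cO(X)\cap\cU_v\qquad\text{and}\qquad F_w\cap\cO(X)=\cO(X)\cap\cU_{(w,v)}\quad\text{for } w\in F.
\]
Since $\sr(S)\leq s$, Theorem~\ref{thm:vdK}(1) shows that the first poset is $d$-acyclic, and that the second is $(d-k')$-acyclic if $w$ has length $k'$. Theorem~\ref{thm:vdK}(2) completes the proof.
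\end{proof}

\section{Higher relative property (T)}\label{sec:relative}

Throughout this section $R$ is finitely generated and $m\geq6q+3s+3$. We write $M=R^m$ and $G=M\rtimes\E_m$, and we fix a unitary representation $V$ of $G$ with $V^M=0$. Our goal is to prove Theorem~\ref{thm:C}.

The group $G$ acts on block sequences through $\E_m$, and we denote the stabilizer of $\sigma$ by $G_\sigma$. A submodule $N\subseteq M$ is a subgroup of $G$, so it has an associated projection $P_N$. By \eqref{eq:commute}, these projections commute and satisfy
\begin{equation}\label{eq:lattice}
P_NP_{N'}=P_{N+N'},\qquad P_0=1,\qquad P_M=0.
\end{equation}
For a block sequence $\sigma$ we set
\[
Q_\sigma=\prod_{B\in\sigma}(1-P_{\bar B}).
\]
Then $gQ_\sigma g^{-1}=Q_{g\sigma}$ for $g\in G$, so $Q_\sigma V$ is a representation of $G_\sigma$. We will show that its cohomology vanishes in degrees at most $q$, first for long sequences and then by downward induction on the length.

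\subsection{Long block sequences}

The following K\"unneth-type lemma is standard.

\begin{lemma}\label{lem:product}
Let $\Lambda_1,\dots,\Lambda_k$ be groups with property (T). Let $W$ be a unitary representation of their product with $W^{\Lambda_i}=0$ for every $i$. Then $H^j(\Lambda_1\times\dots\times\Lambda_k;W)=0$ for $j<k$.
\end{lemma}

\begin{proof}
We use induction on $k$, starting from $k=0$. Let $\Lambda'=\Lambda_2\times\dots\times\Lambda_k$. By the induction hypothesis and the Hochschild--Serre spectral sequence, it suffices to show that $H^{k-1}(\Lambda';W)^{\Lambda_1}=0$.

Let $\Delta=\sum_g(1-g)$, where $g$ runs through a finite symmetric generating set of $\Lambda_1$. By property (T), the operator $\Delta$ is invertible on $W$. It commutes with $\Lambda'$, so it is invertible on $H^{k-1}(\Lambda';W)$. On the other hand, it annihilates every $\Lambda_1$-invariant class.
\end{proof}

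\begin{lemma}\label{lem:long}
If $\sigma$ has length $k$ with $q+1\leq k\leq2q+1$, then $H^j(G_\sigma;Q_\sigma V)=0$ for $j\leq q$.
\end{lemma}

\begin{proof}
Since $3k\leq m-s$, Lemma~\ref{lem:transitive} allows us to assume that the $i$-th block $B_i$ of $\sigma$ is represented by $(e_{3i-2},e_{3i-1},e_{3i})$. Realize $G$ as a group of $(m+1)\times(m+1)$ matrices, with $M$ in the last column, and put $r=m+1-3k$. The elements of $G_\sigma$ have the form
\[
\begin{pmatrix}\operatorname{diag}(g_1,\dots,g_k)&*\\0&h\end{pmatrix},\qquad g_i\in\E_3,\quad h\in\GL_r(R).
\]
All such matrices with $h=1$ belong to $G_\sigma$, and they form a normal subgroup. This subgroup is the direct product of groups $\Lambda_1,\dots,\Lambda_k$, where $\Lambda_i$ consists of those matrices that differ from the identity only in the $i$-th triple of rows. We have
\[
\Lambda_i\cong\Mat_{3\times r}(R)\rtimes\E_3.
\]

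As $R$ is finitely generated, $\E_3$ has property (T) \cite[Theorem 1.1]{EJ}, and the pair $(R^2\rtimes\E_2,R^2)$ has relative property (T) \cite{Kas,EJ}. The group $\Mat_{3\times r}(R)$ is a sum of $2r$ such copies of $R^2$. Hence $\Lambda_i$ has property (T).

The group $\Lambda_i$ contains the translations by $\bar B_i$, so it has no nonzero invariant vector in $Q_\sigma V$. By Lemma~\ref{lem:product}, the cohomology of $\Lambda_1\times\dots\times\Lambda_k$ with coefficients in $Q_\sigma V$ vanishes in degrees less than $k$. The Hochschild--Serre spectral sequence gives the same for $G_\sigma$.
\end{proof}

\subsection{A resolution by non-invariant vectors}

Fix a block sequence $\sigma$. Let $Z_p$ be the set of those $\tau$ of length $p$ for which $(\sigma,\tau)$ is a block sequence. We define a complex of $G_\sigma$-modules by
\[
\cC_\sigma^p=\prod_{\tau\in Z_p}Q_{(\sigma,\tau)}V,\qquad(\delta f)(\tau)=\sum_i(-1)^iQ_\tau f(d_i\tau).
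\]
The action is given by $(gf)(\tau)=gf(g^{-1}\tau)$. Note that $\cC^0_\sigma=Q_\sigma V$.

\begin{lemma}\label{lem:resolution}
If $\sigma$ has length at most $q$, then $H^p(\cC_\sigma^\bullet)=0$ for $p\leq q$.
\end{lemma}

\begin{proof}
Let $\cA$ be the complex linear span of the projections $P_N$. By \eqref{eq:lattice}, it is a commutative unital algebra spanned by idempotents. Consider the chain complex of projective $\cA$-modules
\[
D_p=\bigoplus_{\tau\in Z_p}Q_\tau\cA.
\]
Its differential is the alternating sum of the inclusions $Q_\tau\cA\subseteq Q_{d_i\tau}\cA$. We have $\cC^\bullet_\sigma=\Hom_\cA(D_\bullet,Q_\sigma V)$. A nonnegatively graded complex of projective modules that is exact in degrees at most $q$ admits a contraction in these degrees. It therefore suffices to show that $H_p(D_\bullet)=0$ for $p\leq q$. This can be checked after localizing at each maximal ideal of $\cA$.

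A local ring has no idempotents other than $0$ and $1$. Hence each such localization of $\cA$ is $\C$, and the localization map is a character $\chi\colon\cA\to\C$. Define
\[
K=\{x\in M:\chi(P_{xR})=1\}.
\]
By \eqref{eq:lattice}, the family of submodules $N$ with $\chi(P_N)=1$ is closed under finite sums and under passing to submodules. So $K$ is a submodule, and a finitely generated submodule $N$ satisfies $\chi(P_N)=1$ exactly when $N\subseteq K$. In particular $K\neq M$, because $P_M=0$.

It follows that $\chi(Q_\tau)=1$ if $\tau$ is a simplex of $Z(\sigma,K)$, and that $\chi(Q_\tau)=0$ otherwise. Thus the localization of $D_\bullet$ is the reduced chain complex of $Z(\sigma,K)$ with complex coefficients. Our assumption on $m$ gives $\lfloor m/3\rfloor-s-2-q\geq q-1$. By Proposition~\ref{prop:blocks}, the localized complex is exact in degrees $p\leq q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

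\begin{proof}[Proof of Theorem~\ref{thm:C}]
We show that $H^j(G_\sigma;Q_\sigma V)=0$ for all $j\leq q$ and all block sequences $\sigma$ of length $k\leq2q+1$. The argument is by downward induction on $k$. Lemma~\ref{lem:long} covers $k\geq q+1$, so assume that $k\leq q$.

The module $\cC_\sigma^p$ is a product of modules coinduced from the representations $Q_{(\sigma,\tau)}V$ of the subgroups $G_{(\sigma,\tau)}$, with one factor for each $G_\sigma$-orbit in $Z_p$. For $1\leq p\leq q+1$, the sequence $(\sigma,\tau)$ has length between $k+1$ and $2q+1$. Shapiro's lemma and the induction hypothesis give
\[
H^j(G_\sigma;\cC^p_\sigma)=0\quad\text{for } 1\leq p\leq q+1\text{ and } j\leq q.
\]
The groups $H^j(G_\sigma;\cC_\sigma^p)$ form the first page of a hypercohomology spectral sequence. By Lemma~\ref{lem:resolution}, it converges to zero in total degrees at most $q$. For $j\leq q$, all differentials leaving the term $H^j(G_\sigma;\cC^0_\sigma)$ have trivial target, and no differential enters it. This term therefore vanishes, which completes the induction.

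For the empty sequence $\sigma$ we have $G_\sigma=G$ and $Q_\sigma V=V$. This proves the theorem.
\end{proof}

\end{document}
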